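\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Prescribed Hodge Numbers in Even Weight with Middle Hodge Number at Least Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Simpson's problem of deciding which sequences are the Hodge numbers of a single cohomology group of a smooth complex projective variety. Schreieder solved this problem in odd weight. In weight $2m$ he realized every symmetric sequence whose middle term $h^{m,m}$ is at least a quadratic function of $m$, and he left open whether that bound is optimal for $m\ge2$. We prove that the condition $h^{m,m}\ge 2$ suffices for every $m$, in every dimension greater than $2m$. For $m\le4$ we prove that the necessary condition $h^{m,m}\ge1$ suffices, which completes the solution in all weights up to $9$. As a consequence, the primitive Hodge numbers in a given even weight satisfy no constraint other than Hodge symmetry.
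\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{symmetric sequence of weight $k\ge1$} is a family of nonnegative integers $a^{p,q}$, indexed by the pairs $p,q\ge0$ with $p+q=k$, such that $a^{p,q}=a^{q,p}$. A smooth complex projective variety $X$ \emph{realizes} this sequence if the summands of the Hodge decomposition
\[H^k(X,\C)=\bigoplus_{p+q=k}H^{p,q}(X)\]
have dimensions $h^{p,q}(X)=a^{p,q}$. The \emph{construction problem in weight $k$}, raised by Simpson \cite{simpson}, asks which symmetric sequences are realized. There is one obvious restriction. If $k=2m$ and $H^k(X,\C)\ne0$, then the $m$-th power of an ample class is nonzero, so that $h^{m,m}(X)\ge1$.

Schreieder \cite[Theorem 1]{schreieder} showed that every symmetric sequence of odd weight $k$ is realized in every dimension greater than $k$. In even weight $k=2m$ he obtained the same conclusion under the hypothesis
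\begin{equation}\label{quadratic}
a^{m,m}\ge m\left\lfloor\frac{m+3}{2}\right\rfloor+\left\lfloor\frac m2\right\rfloor^2 .
\end{equation}
For $m=1$ he improved this to the optimal hypothesis $a^{1,1}\ge1$ \cite[Theorem 15]{schreieder}, and he left open whether (\ref{quadratic}) is optimal for $m\ge2$ \cite[Section 1.1]{schreieder}. Some condition on the dimension is needed, since every smooth projective surface has $h^{1,1}>h^{2,0}$ \cite[Section 1.3]{schreieder}.

Two weaker forms of the problem have been solved. Arapura \cite{arapura} found every symmetric sequence as the Hodge numbers of a sub-Hodge structure of the cohomology of a power of a CM elliptic curve. Paulsen and Schreieder \cite{paulsen} showed that the whole Hodge diamond can be prescribed modulo any integer. Neither result gives control of the size of $h^{m,m}(X)$.

In this paper, we replace the bound (\ref{quadratic}) by a constant. Theorem \ref{maintwo} states that, for every $m\ge1$, each symmetric sequence of weight $2m$ with
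\[a^{m,m}\ge2\]
is realized in every dimension greater than $2m$. Theorem \ref{mainone} states that for $m\le4$ the same holds whenever $a^{m,m}\ge1$. For comparison, the right side of (\ref{quadratic}) equals $5$, $10$, and $16$ for $m=2$, $3$, and $4$.

Thus the bound (\ref{quadratic}) is never optimal, and the construction problem is completely solved in all weights up to $9$ (Corollary \ref{lowweight}). Its analogue for primitive cohomology is completely solved in all even weights (Corollary \ref{primitive}). The one case of the construction problem that we do not settle is that of sequences with $a^{m,m}=1$ and $m\ge5$.

To see what is involved, consider the sequence $(a,0,\ldots,0,2,0,\ldots,0,a)$ of weight $2m\ge4$. Apart from the two middle classes, a variety realizing it carries a Hodge structure with Hodge numbers $(a,0,\ldots,0,a)$. Such Hodge structures cannot vary in families, by Griffiths transversality, and little is known about which of them occur in geometry (see \cite{totaro}). Schreieder obtains them as the invariants of a finite group acting on a product of curves. In his construction, further classes of type $(m,m)$ come from the fundamental classes of the curves, from the projective space used to make the action free, and from the blow-ups used to combine different Hodge types.

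We also work with invariants of finite groups, and we avoid these classes in two steps. First, we carry out the Godeaux--Serre construction \cite{serre,atiyah} on a projective join in place of a product. This merges the hyperplane classes of any number of factors into a single class. Second, we arrange copies of the elliptic curve with complex multiplication by $\Q(i)$ on the nodes of a rooted tree of depth $2m-1$. For a suitable finite group, the invariant classes of lowest odd degree are products along the paths from the root to the leaves. We pair these classes with the first cohomology of one auxiliary curve, which is the Galois closure of a tower of covers of $\PP^1$ modelled on the same tree. The pairing produces exactly two classes in degree $2m$, of any prescribed conjugate types. The unwanted classes on the product of elliptic curves have even degree, so pairing them with the curve moves them into odd degree, where they do no harm.

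Section \ref{background} collects the standard facts that we use, and Section \ref{joins} treats the construction with joins. Sections \ref{trees} and \ref{covers} introduce the product of elliptic curves and the auxiliary curve, and Section \ref{blocks} pairs them. The two main theorems are proved in Section \ref{mainresults}. Section \ref{applications} derives their consequences and comments on the remaining case.

\section{Background on Hodge Numbers and Group Actions}\label{background}

All varieties are irreducible and defined over $\C$. Cohomology has rational coefficients unless others are indicated, and it carries Deligne's mixed Hodge structure \cite{deligne}. We write $\Q(-j)$ for the one-dimensional Hodge structure of type $(j,j)$, and $V(-j)=V\otimes\Q(-j)$.

\subsection{Primitive Cohomology and Blow-Ups}

Let $W$ be a smooth projective variety of dimension $w$ with an ample class $h$. The Hard Lefschetz Theorem gives
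\begin{equation}\label{lefdecomp}
H^*(W)=\bigoplus_{j=0}^{w}\ \bigoplus_{a=0}^{w-j}h^a\,H^j_{\mathrm{prim}}(W),
\end{equation}
where multiplication by $h^a$ on $H^j_{\mathrm{prim}}(W)$ is injective for $a\le w-j$ and zero for $a>w-j$. For $p+q\le w$, the \emph{primitive Hodge number} of type $(p,q)$ is therefore $h^{p,q}(W)-h^{p-1,q-1}(W)$.

If $\widetilde W$ is the blow-up of $W$ along a smooth subvariety $Y$ of codimension $c\ge2$, then by \cite[Theorem 7.31]{voisin}
\begin{equation}\label{blowup}
H^i(\widetilde W)\cong H^i(W)\oplus\bigoplus_{j=1}^{c-1}H^{i-2j}(Y)(-j).
\end{equation}
In particular, blowing up a point adds one copy of $\Q(-j)$ to $H^{2j}(W)$ for $0<j<w$ and changes nothing else.

\subsection{Finite Group Actions}

Groups act on varieties on the left, and on cohomology by pullback. If a finite group $\Gamma$ acts on a quasi-projective variety $U$, then $H^*(U/\Gamma)=H^*(U)^\Gamma$. We will often use that taking invariants under a finite group is exact in characteristic zero.

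\begin{rem}\label{induced}
Suppose that a finite group acts on a direct sum of vector spaces and permutes the summands transitively. Then the projection to any one summand identifies the invariants of the group with the invariants, in that summand, of its stabilizer.
\end{rem}

\subsection{Linear Sections}

We need the Lefschetz Hyperplane Theorem for varieties that are not complete.

\begin{thm}\label{gm}(Goresky--MacPherson \cite[Part II, Section 1.2]{gm})
Let $U$ be a smooth locally closed subvariety of a projective space, and let $1\le n\le\dim U$. If $\Lambda$ is a general linear subspace of codimension $\dim U-n$, then the restriction map $H^i(U)\to H^i(U\cap\Lambda)$ is an isomorphism for $i<n$.
\end{thm}

\section{Joins and the Godeaux--Serre Construction}\label{joins}

The Godeaux--Serre construction removes the fixed points of a finite group by adjoining a large representation and passing to a general linear section of the quotient. It goes back to \cite{serre,atiyah}; see \cite{kresch} for a version for stacks and \cite{schreieder} for its use in the construction problem. We give a form of it that identifies several polarizations with one another and creates no further class.

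\begin{defn}
Let $\Gamma$ be a finite group. A \emph{$\Gamma$-system} consists of a nonempty finite $\Gamma$-set $I$, a smooth projective variety $W_v\subseteq\PP(V_v)$ with affine cone $\widehat W_v\subseteq V_v$ for each $v\in I$, and a linear action of $\Gamma$ on $\bigoplus_{v\in I}V_v$ such that
\[\gamma V_v=V_{\gamma v}\quad\text{and}\quad\gamma\widehat W_v=\widehat W_{\gamma v}\qquad\text{for all }\gamma\in\Gamma,\ v\in I.\]
The group $\Gamma$ then acts on $W=\prod_{v\in I}W_v$ and permutes the hyperplane classes $h_v\in H^2(W)$ of the factors. The \emph{primitive algebra} of the system is the graded algebra
\[P^*=H^*(W)/(h_v\mid v\in I).\]
\end{defn}

\begin{prop}\label{join}
Let $n\ge2$, and let $P^*$ be the primitive algebra of a $\Gamma$-system with $\dim W_v\ge n$ for all $v$. Let $Z$ be a smooth projective variety with an action of $\Gamma$, and put
\[S^*=\bigl(P^*\otimes H^*(Z)\bigr)^\Gamma.\]
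Then there is a smooth projective variety $X$ of dimension $n$ with isomorphisms of Hodge structures
\[H^i(X)\cong\bigoplus_{j\ge0}S^{i-2j}(-j)\qquad\text{for all }i<n.\]
\end{prop}

The proof uses the smooth variety
\[T=\Bigl(\prod_{v\in I}\bigl(\widehat W_v\setminus\{0\}\bigr)\Bigr)\Big/\,\mathbb{G}_m,\]
where $\mathbb{G}_m$ scales all factors simultaneously. Let $\mathfrak a\subset H^*(W)$ be the ideal generated by the differences $h_v-h_{v'}$, and put $Q^*=H^*(W)/\mathfrak a$. The classes $h_v$ have a common image $h\in Q^2$, which is $\Gamma$-invariant, and $Q^*/hQ^*=P^*$.

\begin{lem}\label{torus}
Suppose that $\dim W_v\ge n$ for all $v$, and let $i<n$. Then pullback along $T\to W$ induces an isomorphism $Q^i\cong H^i(T)$, and multiplication by $h$ is injective from $Q^{i-2}$ to $Q^i$.
\end{lem}

\begin{proof}
Take variables $t_v$ of degree $2$ and consider the free graded $\Q[t_v\mid v\in I]$-module
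\[F=\Q[t_v\mid v\in I]\otimes\bigotimes_{v\in I}H^*_{\mathrm{prim}}(W_v).\]
Sending $t_v$ to $h_v$ defines a map of modules $F\to H^*(W)$. For a single factor of dimension $w$, this map is surjective by (\ref{lefdecomp}), and its kernel lies in degrees at least $w+2$. By the K\"unneth formula, $F\to H^*(W)$ is therefore bijective in degrees at most $n+1$.

Fix $v_0\in I$. The elements $t_v-t_{v_0}$ for $v\ne v_0$ form a regular sequence on $F$, and the quotient of $F$ by them is a free $\Q[t_{v_0}]$-module. This proves the second assertion.

The map $T\to W$ is a principal bundle under the torus $\mathbb{G}_m^{I}/\mathbb{G}_m$. Up to sign, its Chern classes are the $h_v-h_{v_0}$ for $v\ne v_0$. Its Leray spectral sequence has
\[E_2^{a,b}=H^a(W)\otimes\textstyle\bigwedge^b\Q^{|I|-1},\]
and $d_2$ is the Koszul differential of these classes. The term $E_3^{a,b}$ depends only on the cohomology of $W$ in degrees at most $a+2$. For $a<n$ it can thus be computed with $F$ in place of $H^*(W)$. By regularity, for $a<n$ we get $E_3^{a,b}=0$ if $b>0$, and $E_3^{a,0}=Q^a$. Hence the only nonzero term of total degree $i<n$ is $E_3^{i,0}$, and all later differentials into it have zero source. This proves the first assertion.
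\end{proof}

\begin{proof}[Proof of Proposition \ref{join}]
Let $R$ be the direct sum of $n+1$ copies of the regular representation of $\Gamma$. Let
\[J\subseteq\PP\Bigl(\bigoplus_{v\in I}V_v\oplus R\Bigr)\]
be the projective variety with affine cone $\prod_v\widehat W_v\times R$, that is, the join of the $W_v$ and $\PP(R)$. Let $J^\circ\subset J$ be the open set on which the component in every $V_v$ is nonzero. Its complement has codimension $\min_v(\dim W_v+1)>n$. Forgetting the component in $R$ makes $J^\circ$ a $\Gamma$-equivariant vector bundle over $T$. In particular, $J^\circ$ is smooth.

Let $\gamma\in\Gamma$ be nontrivial, and consider the fibre $\{[x:r]\mid r\in R\}$ of $J^\circ$ over a point $[x]\in T$. If this fibre contains a fixed point of $\gamma$, then $\gamma x=\lambda x$ for a scalar $\lambda$, and the fixed points in the fibre are given by $\gamma r=\lambda r$. Since $\gamma$ is not a scalar on the regular representation, this eigenspace has codimension at least $n+1$ in $R$. So $\Gamma$ acts freely on an invariant open set $J'\subseteq J^\circ$ whose complement in $J$ has codimension greater than $n$.

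It follows that $U=(J'\times Z)/\Gamma$ is a smooth open subset of the projective variety $\overline U=(J\times Z)/\Gamma$, with complement of codimension greater than $n$. Embed $\overline U$ in a projective space and let $X$ be a general linear section of $\overline U$ of dimension $n$. Then $X$ is projective and is contained in $U$. It is smooth and irreducible by Bertini's theorems. For $i<n$ we have
\[H^i(X)\cong H^i(U)\cong H^i(J'\times Z)^\Gamma\cong H^i(J^\circ\times Z)^\Gamma\cong H^i(T\times Z)^\Gamma.\]
The first isomorphism is Theorem \ref{gm}. The third holds because removing a closed subset of codimension greater than $n$ from a smooth variety does not change its cohomology in degrees at most $2n$. All of these maps are induced by morphisms of varieties, so they respect the mixed Hodge structures.

By Lemma \ref{torus}, $H^i(X)$ is thus the part of degree $i$ of $(Q^*\otimes H^*(Z))^\Gamma$, and multiplication by $h$ gives an exact sequence
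\[0\longrightarrow H^{i-2}(X)(-1)\longrightarrow H^i(X)\longrightarrow S^i\longrightarrow0.\]
This sequence splits because $H^i(X)$ is polarizable. The proposition follows by induction on $i$.
\end{proof}

\section{Products of Elliptic Curves Indexed by a Tree}\label{trees}

Throughout Sections \ref{trees}--\ref{blocks}, we fix an odd integer $d\ge1$ and an even integer $N\ge4$.

\subsection{The Elliptic Curve}

Let $E$ be the smooth projective model of the curve
\[y^4=x(1-x)^2.\]
The group $\mu_4$ of fourth roots of unity acts on $E$ by $\zeta\cdot(x,y)=(x,\zeta y)$. The quotient map $x\colon E\to\PP^1$ has ramification indices $4$, $2$, and $4$ over $0$, $1$, and $\infty$, so $E$ has genus one. The form
\[\omega=\frac{(1-x)\,dx}{y^3}\]
is holomorphic on $E$, and it satisfies $\zeta^*\omega=\zeta\omega$. We fix a $\mu_4$-equivariant embedding $E\subset\PP(V_E)$, where $V_E$ is a linear representation of $\mu_4$.

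\subsection{The Groups $\Gamma$ and $G$}

Let $\cT$ be the rooted tree whose nodes are the words of length at most $d$ in the alphabet $\{1,\ldots,N\}$. The root is the empty word, and the \emph{children} of a word $v$ of length less than $d$ are $v1,\ldots,vN$. We write $|w|$ for the length of $w$, and $w\preceq w'$ if $w$ is a prefix of $w'$. Put
\[I=\{v\mid 0\le|v|<d\},\qquad\cN=\{w\mid1\le|w|\le d\},\qquad\cL=\{\ell\mid|\ell|=d\}.\]
The elements of $\cL$ are the \emph{leaves}. Two distinct leaves are \emph{siblings} if they are children of the same word.

The group $\Aut(\cT)$ of automorphisms of the rooted tree is the $d$-fold iterated wreath product of the symmetric group $\mathfrak S_N$. Define
\[\Gamma=\mu_4^{\cN}\rtimes\Aut(\cT)\qquad\text{and}\qquad G=\mu_4^{\cL}\rtimes\Aut(\cT).\]
Multiplication along paths,
\[(\zeta_w)_{w\in\cN}\longmapsto\Bigl(\prod_{w\in\cN,\ w\preceq\ell}\zeta_w\Bigr)_{\ell\in\cL},\]
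is a surjective homomorphism $\mu_4^{\cN}\to\mu_4^{\cL}$ that commutes with $\Aut(\cT)$. It therefore extends to a surjection $\Gamma\to G$. We denote the kernel by $K\subseteq\mu_4^{\cN}$ and identify $G$ with $\Gamma/K$.

For a word $w$, let $G_w\subseteq G$ be its stabilizer, where $G$ acts on $\cT$ through $\Aut(\cT)$. For a leaf $\ell$, the coordinate indexed by $\ell$ defines a surjective character
\[\chi_\ell\colon G_\ell\to\mu_4,\qquad(\zeta,\sigma)\mapsto\zeta_\ell.\]

\subsection{The System Attached to a Choice of Signs}\label{signs}

Let $\varepsilon=(\varepsilon_1,\ldots,\varepsilon_d)\in\{\pm1\}^d$. We let $\Gamma$ act on $A=E^{\cN}$ by
\[\bigl((\zeta,\sigma)\cdot a\bigr)_w=\zeta_w^{\,\varepsilon_{|w|}}\cdot a_{\sigma^{-1}w}.\]
For $v\in I$, let $W_v\cong E^N$ be the product of the factors indexed by the children of $v$, with its Segre embedding in $\PP(V_E^{\otimes N})$. Then $A=\prod_{v\in I}W_v$. The action of $\Gamma$ lifts to $\bigoplus_{v\in I}V_E^{\otimes N}$, by permuting the tensor factors and acting on each through $\mu_4$. We obtain a $\Gamma$-system whose members have dimension $N$. Let $P_\varepsilon^*$ be its primitive algebra.

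For $w\in\cN$, let $e_w\in H^2(A)$ be the pullback of the class of a point from the factor indexed by $w$. Let $\alpha_w\in H^1(A,\C)$ be the pullback from that factor of $\omega$ if $\varepsilon_{|w|}=1$, and of $\overline\omega$ if $\varepsilon_{|w|}=-1$. In both cases,
\begin{equation}\label{alphaaction}
(\zeta,\sigma)^*\alpha_w=\zeta_w\,\alpha_{\sigma^{-1}w}.
\end{equation}
The hyperplane class $h_v$ is a positive multiple of $e_{v1}+\cdots+e_{vN}$.

A \emph{monomial} is a product, over all $w\in\cN$ in some order, of one of the four classes $1$, $\alpha_w$, $\overline\alpha_w$, $e_w$. Its \emph{label} at $w$ is $c_w=0$, $1$, $-1$, $0$ respectively. Up to sign, the monomials form a basis of $H^*(A,\C)$, and $\mu_4^{\cN}$ acts on a monomial by the character $\prod_w\zeta_w^{c_w}$. This character is trivial on $K$ exactly when it is pulled back from $\mu_4^{\cL}$, which means that
\begin{equation}\label{labels}
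c_w\equiv\sum_{\ell\in\cL,\ w\preceq\ell}c_\ell\pmod4\qquad\text{for all }w\in\cN.
\end{equation}

\begin{lem}\label{noinvariants}
We have $(P_\varepsilon^*)^\Gamma=\Q$, concentrated in degree $0$.
\end{lem}

\begin{proof}
The invariants of $\mu_4^{\cN}$ in $H^*(A)$ form the algebra generated by the $e_w$. Since this group fixes each $h_v$, its invariants in $P_\varepsilon^*$ are $\bigotimes_{v\in I}B_v$, where
\[B_v=\Q[e_{v1},\ldots,e_{vN}]\big/\bigl(e_{v1}^2,\ldots,e_{vN}^2,\ e_{v1}+\cdots+e_{vN}\bigr).\]
A symmetric polynomial in variables of square zero is a polynomial in their sum. Hence $B_v^{\mathfrak S_N}=\Q$.

For $v\in I$, let $\mathfrak S_v\cong\mathfrak S_N$ be the subgroup of $\Aut(\cT)$ that permutes the letter following the prefix $v$. It acts on $B_v$ in the standard way, and it acts trivially on $B_{v'}$ when $v'\ne v$ and $|v'|\le|v|$. So an element of $\bigotimes_{|v|\le j}B_v$ that is fixed by all $\mathfrak S_v$ with $|v|=j$ lies in $\bigotimes_{|v|<j}B_v$. Applying this for $j=d-1,\ldots,0$ shows that every $\Gamma$-invariant is a constant.
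\end{proof}

For a leaf $\ell$ with nonempty prefixes $w_1,\ldots,w_d=\ell$, in order of length, put
\[\theta_\ell=\alpha_{w_1}\alpha_{w_2}\cdots\alpha_{w_d}\in H^d(A,\C).\]

\begin{lem}\label{paths}
The invariants of $K$ satisfy the following.
\begin{enumerate}
\item If $i$ is odd and $i<d$, then $(P_\varepsilon^i)^K=0$.
\item The classes $\theta_\ell$ and $\overline\theta_\ell$, for $\ell\in\cL$, give a basis of $(P_\varepsilon^d)^K\otimes\C$. The group $G$ permutes the lines $\C\theta_\ell$ transitively, and $G_\ell$ acts on $\C\theta_\ell$ by $\chi_\ell$.
\item If $d\ge3$, then $H^2(A,\C)^K$ has a basis consisting of the classes $e_w$ for $w\in\cN$ and the classes $\alpha_\ell\overline\alpha_{\ell'}$ for ordered pairs of siblings $(\ell,\ell')$. The group $G_w$ fixes $e_w$, and $G_\ell\cap G_{\ell'}$ acts on $\alpha_\ell\overline\alpha_{\ell'}$ by $\chi_\ell\chi_{\ell'}^{-1}$.
\end{enumerate}
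\end{lem}

\begin{proof}
Consider a $K$-invariant monomial. For $1\le j\le d$, let $n_j$ be the number of words of length $j$ with nonzero label. Summing (\ref{labels}) over the words of length $j$ gives
\[n_j\equiv\sum_{|w|=j}c_w\equiv\sum_{\ell\in\cL}c_\ell\pmod2,\]
so all the $n_j$ have the same parity. The degree of the monomial is $n_1+\cdots+n_d$ plus twice the number of factors $e_w$.

If the degree is odd, then every $n_j$ is odd, and the degree is at least $d$. Thus $H^i(A)^K=0$ for odd $i<d$, which gives (1).

If the degree equals $d$, then every $n_j$ equals $1$ and there is no factor $e_w$. Let $\ell$ be the unique leaf with nonzero label. By (\ref{labels}), all nonempty prefixes of $\ell$ have the label $c_\ell$, so the monomial is $\pm\theta_\ell$ or $\pm\overline\theta_\ell$. Conversely, these monomials satisfy (\ref{labels}). The kernel of $H^d(A)\to P_\varepsilon^d$ is $\sum_vh_vH^{d-2}(A)$. It has no $K$-invariants, because $K$ fixes each $h_v$ and $H^{d-2}(A)^K=0$. Hence $H^d(A)^K\cong(P_\varepsilon^d)^K$. The statements about $G$ in (2) follow from (\ref{alphaaction}).

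Finally, suppose that $d\ge3$, and that the monomial has degree $2$ and is not one of the $e_w$. The $n_j$ cannot be odd, so the two words with nonzero label have the same length. By (\ref{labels}) some leaf has nonzero label, so both words are leaves. Their parents lie in $\cN$ and have label $0$. By (\ref{labels}) again, the two leaves are siblings with opposite labels. Conversely, such monomials satisfy (\ref{labels}). Since siblings have the same proper prefixes, the character in (3) is given by (\ref{alphaaction}).
\end{proof}

\section{A Galois Cover of the Line with Group $G$}\label{covers}

For a nonconstant morphism $u$ from a smooth projective curve to $\PP^1$, let $\Br(u)\subset\PP^1$ be its set of branch points and let $\Mon(u)$ be its monodromy group. The first lemma is a standard criterion for the monodromy group of a composite to be a full wreath product; compare \cite{odoni}.

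\begin{lem}\label{wreath}
Let $u\colon Y\to\PP^1$ and $g\colon\PP^1\to\PP^1$ be nonconstant morphisms of smooth projective curves. Suppose that $g$ is injective on $\Br(u)$ and that $g(\Br(u))$ is disjoint from $\Br(g)$. Then
\[|\Mon(g\circ u)|=|\Mon(u)|^{\deg g}\cdot|\Mon(g)|.\]
\end{lem}

\begin{proof}
Choose a base point $t_0\notin\Br(g\circ u)$. The fibre of $g\circ u$ over $t_0$ is the union of the sets $u^{-1}(z)$ for $z\in g^{-1}(t_0)$. The kernel of the surjection $\Mon(g\circ u)\to\Mon(g)$ is contained in the product of the copies of $\Mon(u)$ acting on these sets. We show that it contains each factor.

Fix $z\in g^{-1}(t_0)$ and $b\in\Br(u)$. Take a loop, avoiding $g^{-1}(\Br(g\circ u))$, that follows a path from $z$ to a point near $b$, circles $b$ once, and returns along the same path. Since $g(b)\notin\Br(g)$, the image of this loop under $g$ has $\deg g$ closed lifts, and each circles a different point of $g^{-1}(g(b))$. Among these points, only $b$ lies in $\Br(u)$. So the monodromy of $g\circ u$ along the image loop is trivial on $u^{-1}(z')$ for $z'\ne z$, and on $u^{-1}(z)$ it is the monodromy of $u$ along the original loop. Loops of this kind generate $\pi_1(\PP^1\setminus\Br(u),z)$, which proves the claim.
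\end{proof}

Our tower is built from the polynomial
\[f(x)=x(1-x)^{N-1}.\]
Polynomials of this shape are familiar from the imprimitive hypergeometric groups of Beukers and Heckman \cite{beukers}. Part (3) of Proposition \ref{curve} below reflects the rigidity of those local systems, though we prove it directly.

\begin{lem}\label{topstep}
We have $\Mon(f)=\mathfrak S_N$, and the composite $f\circ x\colon E\to\PP^1$ has monodromy group $\mu_4^N\rtimes\mathfrak S_N$.
\end{lem}

\begin{proof}
The local monodromies of $f$ at $\infty$, $0$, and $f(1/N)$ are an $N$-cycle, an $(N-1)$-cycle, and a transposition. The first two generate a doubly transitive group, so $\Mon(f)=\mathfrak S_N$.

The monodromy group $H$ of $f\circ x$ commutes with the action of $\mu_4$ on $E$, so it is a subgroup of $\mu_4^N\rtimes\mathfrak S_N$ that surjects onto $\mathfrak S_N$. Near $x=\infty$, the function $y$ is a unit times $x^{3/4}$. Hence the $N$-th power of the local monodromy at $\infty$ multiplies $y$ by the same primitive fourth root of unity on all sheets, and $H$ contains the diagonal copy of $\mu_4$.

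Near $x=0$ the function $y$ is a unit times $x^{1/4}$, and near $x=1$ it is a unit times $(1-x)^{1/2}$. Hence, for a suitable numbering of the sheets, the $(N-1)$-th power of the local monodromy at $0$ is $(i^{N-1},-1,\ldots,-1)\in\mu_4^N$. So $H$ contains $(-i^{N-1},1,\ldots,1)$. This element has order $4$ because $N$ is even, and its conjugates under $H$ generate $\mu_4^N$.
\end{proof}

\begin{prop}\label{curve}
There is a smooth projective curve $C$ with a faithful action of $G$ such that:
\begin{enumerate}
\item For every word $w$, the curve $C/G_w$ is rational. In particular, $C/G\cong\PP^1$.
\item For every leaf $\ell$, the subspace of $H^1(C,\C)$ on which $G_\ell$ acts by $\chi_\ell^{-1}$ is a line of type $(1,0)$.
\item For all siblings $\ell$ and $\ell'$, the quotient of $C$ by the kernel of $\chi_\ell\chi_{\ell'}^{-1}\colon G_\ell\cap G_{\ell'}\to\mu_4$ is rational.
\end{enumerate}
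\end{prop}

\begin{proof}
Put $f_d=f$ and $u_d=f\circ x\colon E\to\PP^1$. For $j=d-1,\ldots,1$, put $f_j=f\circ\tau_j$ and $u_j=f_j\circ u_{j+1}$, where $\tau_j$ is a general automorphism of $\PP^1$. Since $\Aut(\PP^1)$ is irreducible and doubly transitive, the pair $(u_{j+1},f_j)$ satisfies the hypotheses of Lemma \ref{wreath}. Together with Lemma \ref{topstep}, this gives
\[|\Mon(u_d)|=4^N\,N!\qquad\text{and}\qquad|\Mon(u_j)|=|\Mon(u_{j+1})|^N\,N!.\]
The order of $G$, as a function of the depth of the tree, satisfies the same recursion. Hence $|\Mon(u_1)|=|G|$.

We describe the Galois closure of $u_1$ inside an algebraic closure of $\C(t)$. Put $x_\emptyset=t$. For $v\in I$, let $x_{v1},\ldots,x_{vN}$ be the $N$ solutions of $f_{|v|+1}(X)=x_v$. For each leaf $\ell$, choose $y_\ell$ with $y_\ell^4=x_\ell(1-x_\ell)^2$. The field $\Omega$ generated by these elements is the Galois closure in question. The $x_w$ with $w$ of a given length are distinct, so each $\gamma\in\Gal(\Omega/\C(t))$ satisfies
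\[\gamma(x_w)=x_{\sigma w}\qquad\text{and}\qquad\gamma(y_\ell)=\zeta_{\sigma\ell}\,y_{\sigma\ell}\]
for a unique $(\zeta,\sigma)\in G$. This defines an injective homomorphism $\Gal(\Omega/\C(t))\to G$. It is an isomorphism because the two groups have the same order. Let $C$ be the smooth projective curve with function field $\Omega$, and let $\gamma\in G$ act on $C$ so that $\gamma^*=\gamma^{-1}$ on $\Omega$.

The fixed field of $G_w$ is $\C(t,x_w)=\C(x_w)$. This proves (1).

The fixed field of $\ker\chi_\ell$ is $\C(x_\ell,y_\ell)$. Thus $C/\ker\chi_\ell\cong E$, and $\gamma\in G_\ell$ acts on this quotient as the element $\chi_\ell(\gamma)^{-1}$ of $\mu_4$. The subspace in (2) lies in $H^1(C,\C)^{\ker\chi_\ell}=\C\omega\oplus\C\overline\omega$, so it equals $\C\omega$.

The function field of the curve in (3) is $\C(x_\ell,x_{\ell'},z)$, where $z=y_\ell/y_{\ell'}$. Put
\[s=\frac{1-x_{\ell'}}{1-x_\ell}\ne1.\]
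Since $\ell$ and $\ell'$ are siblings, we have $f(x_\ell)=f(x_{\ell'})$, that is, $x_\ell=s^{N-1}x_{\ell'}$. Substituting this into the definition of $s$ gives $(1-s^N)\,x_{\ell'}=1-s$. Hence $x_\ell$ and $x_{\ell'}$ lie in $\C(s)$, and the function field is $\C(s,z)$. Moreover,
\[z^4=\frac{x_\ell(1-x_\ell)^2}{x_{\ell'}(1-x_{\ell'})^2}=s^{N-3}.\]
As $N-3$ is odd, there are integers $a$ and $b$ with $a(N-3)+4b=1$. The element $\xi=z^as^b$ satisfies $\xi^4=s$ and $\xi^{N-3}=z$. So the function field is $\C(\xi)$.
\end{proof}

\section{Two-Dimensional Hodge Structures of Prescribed Type}\label{blocks}

Put $k=d+1$, and let $p>q\ge0$ with $p+q=k$. Choose $\varepsilon\in\{\pm1\}^d$ with $p-1$ entries equal to $1$ and $q$ entries equal to $-1$. We call the resulting $\Gamma$-system of Section \ref{signs} the \emph{system of type $(p,q)$}, and we write $P^*_{p,q}$ for its primitive algebra. Let $\Gamma$ act on the curve $C$ of Proposition \ref{curve} through $G$, and define
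\[M^i_{p,q}=\bigl(P^{i-1}_{p,q}\otimes H^1(C)\bigr)^\Gamma.\]
Let $\eta\in H^2(C)$ be the class of a point. Since $\Gamma$ acts trivially on $H^0(C)$ and $H^2(C)$, Lemma \ref{noinvariants} gives
\begin{equation}\label{blockdecomp}
\bigl(P^*_{p,q}\otimes H^*(C)\bigr)^\Gamma=\Q\oplus\Q\eta\oplus M^*_{p,q}.
\end{equation}
As in \cite{arapura} and \cite{schreieder}, the classes of type $(p,q)$ will be built from products of eigenforms on curves and their conjugates.

\begin{prop}\label{block}
The Hodge structures $M^i_{p,q}$ have the following properties.
\begin{enumerate}
\item If $i$ is even and $i<k$, then $M^i_{p,q}=0$.
\item The Hodge structure $M^k_{p,q}$ has dimension $2$, with $h^{p,q}=h^{q,p}=1$.
\item We have $M^1_{p,q}=0$. If $k\ge4$, then also $M^3_{p,q}=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $K$ acts trivially on $C$, we have $M^i_{p,q}=\bigl((P^{i-1}_{p,q})^K\otimes H^1(C)\bigr)^G$. So (1) follows from Lemma \ref{paths}(1).

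By Lemma \ref{paths}(2), the space $M^k_{p,q}\otimes\C$ is the direct sum of
\[\Bigl(\bigoplus_{\ell\in\cL}\C\theta_\ell\otimes H^1(C,\C)\Bigr)^G\]
and its complex conjugate. By Remark \ref{induced}, the displayed space is isomorphic to $(\C\theta_\ell\otimes H^1(C,\C))^{G_\ell}$ for any one leaf $\ell$, by a map that preserves Hodge types. The class $\theta_\ell$ has type $(p-1,q)$, and $G_\ell$ acts on it by $\chi_\ell$. By Proposition \ref{curve}(2), this space of invariants is a line of type $(p,q)$. This proves (2).

We have $M^1_{p,q}=H^1(C/G)=0$. Now let $k\ge4$. Then $M^3_{p,q}\otimes\C$ is a quotient of $(H^2(A,\C)^K\otimes H^1(C,\C))^G$. By Lemma \ref{paths}(3) and Remark \ref{induced}, the latter is a direct sum of spaces of the two forms
\[\bigl(\C e_w\otimes H^1(C,\C)\bigr)^{G_w}\qquad\text{and}\qquad\bigl(\C\alpha_\ell\overline\alpha_{\ell'}\otimes H^1(C,\C)\bigr)^{G_\ell\cap G_{\ell'}},\]
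where $\ell$ and $\ell'$ are siblings. The first is isomorphic to $H^1(C/G_w,\C)$, and the second embeds in $H^1(C/\ker(\chi_\ell\chi_{\ell'}^{-1}),\C)$. Both vanish by Proposition \ref{curve}.
\end{proof}

\section{Main Results}\label{mainresults}

In both proofs below, we are given a symmetric sequence $(a^{p,q})$ of weight $k=2m$ and an integer $n>k$. We take $d=k-1$ and choose an even integer $N\ge n$, so that $N\ge4$. We also choose a list
\[(p_1,q_1),\ldots,(p_r,q_r)\]
of pairs with $p_\beta>q_\beta\ge0$ and $p_\beta+q_\beta=k$, in which each such pair $(p,q)$ appears exactly $a^{p,q}$ times. We abbreviate $P^*_\beta=P^*_{p_\beta,q_\beta}$ and $M^*_\beta=M^*_{p_\beta,q_\beta}$. By Proposition \ref{block}(2), the Hodge structure
\[V=\bigoplus_{\beta=1}^rM^k_\beta\]
has $h^{m,m}=0$, and $h^{p,q}=a^{p,q}$ for $p\ne q$.

\subsection{Middle Hodge Number at Least Two}

\begin{thm}\label{maintwo}
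Let $m\ge1$, and let $(a^{p,q})$ be a symmetric sequence of weight $2m$ with $a^{m,m}\ge2$. Then for every $n>2m$, there is a smooth complex projective variety $X$ of dimension $n$ with
\[h^{p,q}(X)=a^{p,q}\qquad\text{for all }p+q=2m.\]
Moreover, $X$ can be chosen so that $H^{2j}(X)\cong\Q(-j)^{\oplus a^{m,m}}$ for $0<j<m$.
\end{thm}

\begin{proof}
By blowing up $a^{m,m}-2$ points, we reduce to the case $a^{m,m}=2$. If $r=0$, take $X=\PP^1\times\PP^{n-1}$. So assume that $r\ge1$.

Compose the quotient map $C\to C/G\cong\PP^1$ with $r$ general automorphisms of $\PP^1$. This gives $r$ Galois covers $C\to\PP^1$ with pairwise disjoint branch loci. Let $Z$ be their fibre product over $\PP^1$, with its action of $G^r$. Since the branch loci are disjoint, $Z$ is smooth. The monodromies around the branch points of any one of the covers lie in the corresponding factor of $G^r$ and generate it, so $Z$ is connected. The quotient of $Z$ by all factors of $G^r$ except one is $C$.

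The disjoint union of the systems of types $(p_1,q_1),\ldots,(p_r,q_r)$ is a $\Gamma^r$-system. Its members have dimension $N\ge n$, and its primitive algebra is $P^*=P^*_1\otimes\cdots\otimes P^*_r$. Let $\Gamma^r$ act on $Z$ through $G^r$. We compute
\[S^*=\bigl(P^*\otimes H^*(Z)\bigr)^{\Gamma^r}\]
in even degrees at most $k$.

By Lemma \ref{noinvariants}, we have $(P^*)^{\Gamma^r}=\Q$. So $H^0(Z)$ and $H^2(Z)$ contribute exactly $\Q$ in degree $0$ and $\Q(-1)$ in degree $2$. The remaining contributions are
\[\bigl(P^i\otimes H^1(Z)\bigr)^{\Gamma^r}=\bigl((P^i)^{K^r}\otimes H^1(Z)\bigr)^{G^r}\qquad\text{for odd }i\le d.\]
Now $(P^*)^{K^r}$ is the tensor product of the algebras $(P^*_\beta)^K$. A homogeneous tensor of odd degree has a factor of odd degree, and by Lemma \ref{paths}(1) a nonzero such factor has degree at least $d$. Hence
\[(P^i)^{K^r}=0\quad\text{for odd }i<d,\qquad\text{and}\qquad(P^d)^{K^r}=\bigoplus_{\beta=1}^r(P^d_\beta)^K.\]
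On the summand indexed by $\beta$, all factors of $G^r$ other than the $\beta$-th act trivially. The invariants of these factors in $H^1(Z)$ are $H^1(C)$. Therefore
\[\bigl(P^d\otimes H^1(Z)\bigr)^{\Gamma^r}=\bigoplus_{\beta=1}^r\bigl((P^d_\beta)^K\otimes H^1(C)\bigr)^G=V.\]

Proposition \ref{join} now gives a smooth projective variety $X$ of dimension $n$ with $H^{2j}(X)\cong\Q(-j)^{\oplus2}$ for $0<j<m$, and
\[H^{2m}(X)\cong\Q(-m)^{\oplus2}\oplus V.\qedhere\]
\end{proof}

\subsection{Middle Hodge Number One}

The second class of type $(m,m)$ above comes from the curve $Z$, whose dimension is too small for it to be a member of the system. In low weight we can remove this class by using $N$ copies of $C$ and permuting them.

\begin{thm}\label{mainone}
Let $1\le m\le4$, and let $(a^{p,q})$ be a symmetric sequence of weight $2m$ with $a^{m,m}\ge1$. Then for every $n>2m$, there is a smooth complex projective variety $X$ of dimension $n$ with
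\[h^{p,q}(X)=a^{p,q}\qquad\text{for all }p+q=2m.\]
\end{thm}

\begin{proof}
By Theorem \ref{maintwo}, we may assume that $a^{m,m}=1$. If $r=0$, take $X=\PP^n$. So assume that $r\ge1$. Since $m\le4$, parts (1) and (3) of Proposition \ref{block} give
\begin{equation}\label{connectivity}
M^i_\beta=0\qquad\text{for all }i\le m.
\end{equation}

Choose a $G$-equivariant embedding $C\subset\PP(V_C)$, where $V_C$ is a linear representation of $G$. Put $\Delta=\Gamma^N\rtimes\mathfrak S_N$. For each $\beta$, form the $\Delta$-system whose members are those of $N$ copies of the system of type $(p_\beta,q_\beta)$, together with the one further variety $C^N\subset\PP(V_C^{\otimes N})$. Here the $j$-th factor of $\Gamma^N$ acts on the $j$-th copy of the system and on the $j$-th factor of $C^N$, and $\mathfrak S_N$ permutes the copies and the factors simultaneously. All members have dimension $N$.

Let $\eta_j$ be the pullback of $\eta$ from the $j$-th factor of $C^N$, and put $\lambda=\eta_1+\cdots+\eta_N$. The hyperplane class of $C^N$ is a positive multiple of $\lambda$, so the primitive algebra of this system is
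\[\bigl(P^*_\beta\otimes H^*(C)\bigr)^{\otimes N}\big/(\lambda).\]
Let $S^*_\beta$ be its algebra of $\Delta$-invariants. Since $\lambda$ is invariant, (\ref{blockdecomp}) gives
\[S^*_\beta=D^*_\beta/\lambda D^*_\beta,\qquad\text{where}\qquad D^*_\beta=\Bigl(\bigl(\Q\oplus\Q\eta\oplus M^*_\beta\bigr)^{\otimes N}\Bigr)^{\mathfrak S_N}.\]

Consider a nonzero tensor whose $N$ factors are each $1$, $\eta$, or a homogeneous element of $M^*_\beta$. If its degree is odd, then it has a factor in $M^*_\beta$, so its degree exceeds $m$ by (\ref{connectivity}). Suppose instead that its degree is even and at most $k=2m$. By (\ref{connectivity}), it has at most one factor in $M^*_\beta$. If it has such a factor, then that factor has even degree. By Proposition \ref{block}(1), the factor then lies in $M^k_\beta$, and all other factors equal $1$.

The symmetric polynomials in $\eta_1,\ldots,\eta_N$ are the polynomials in $\lambda$. It follows that
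\[D^{2j}_\beta=\Q\lambda^j\quad\text{for }j<m,\qquad\text{and}\qquad D^k_\beta\cong\Q\lambda^m\oplus M^k_\beta.\]
Hence $S^0_\beta=\Q$ and $S^k_\beta\cong M^k_\beta$, while $S^i_\beta=0$ for even $i$ with $0<i<k$ and for odd $i\le m$.

Now apply Proposition \ref{join} to the disjoint union of these $r$ systems, with the group $\Delta^r$ and with $Z$ a point. Then $S^*=S^*_1\otimes\cdots\otimes S^*_r$. A nonzero tensor with two factors of odd degree has degree greater than $k$. So in even degrees at most $k$, the algebra $S^*$ consists of $\Q$ in degree $0$ and $V$ in degree $k$. The resulting variety $X$ has
\[H^{2m}(X)\cong\Q(-m)\oplus V.\qedhere\]
\end{proof}

\section{Applications to the Construction Problem}\label{applications}

We first record the complete answer in low weight.

\begin{cor}\label{lowweight}
Let $1\le k\le9$ and $n>k$. A symmetric sequence $(a^{p,q})$ of weight $k$ is realized by a smooth complex projective variety of dimension $n$ if and only if $k$ is odd or $a^{k/2,k/2}\ge1$.
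\end{cor}

\begin{proof}
For odd $k$, this is \cite[Theorem 1]{schreieder}. For even $k$, the condition is necessary because of the powers of an ample class, and it is sufficient by Theorem \ref{mainone}.
\end{proof}

For primitive cohomology, there is no exceptional case in any even weight.

\begin{cor}\label{primitive}
Let $m\ge1$ and $n>2m$. Every symmetric sequence of weight $2m$ is the sequence of Hodge numbers of $H^{2m}_{\mathrm{prim}}(X)$ for some smooth complex projective variety $X$ of dimension $n$.
\end{cor}

\begin{proof}
For $m=1$, apply Theorem \ref{mainone} with the middle term increased by one. Now let $m\ge2$, and apply Theorem \ref{maintwo} with the middle term replaced by $2$. The resulting variety has $H^{2m-2}\cong\Q(1-m)^{\oplus2}$. So its primitive Hodge numbers of weight $2m$ are the required ones, except that the middle one is $0$.

It remains to increase the middle primitive Hodge number by one at a time. Blow up a point, and then blow up a linear subspace $\PP^{m-1}$ of the exceptional divisor. The second centre has codimension $n-m+1>m$. By (\ref{blowup}), the two blow-ups together add $j+1$ copies of $\Q(-j)$ to $H^{2j}$ for $1\le j\le m$. So they increase $h^{m,m}-h^{m-1,m-1}$ by one and leave the other primitive Hodge numbers of weight $2m$ unchanged.
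\end{proof}

We return to the example from the introduction.

\begin{cor}\label{gap}
Let $m\ge2$, $a\ge0$, and $n>2m$. There is a smooth complex projective variety $X$ of dimension $n$ with $b_2(X)=2$ such that the quotient of $H^{2m}(X)$ by the span of the products of divisor classes has Hodge numbers $(a,0,\ldots,0,a)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{maintwo} to the sequence $(a,0,\ldots,0,2,0,\ldots,0,a)$. Then $H^2(X)\cong\Q(-1)^{\oplus2}$ is spanned by divisor classes, by the Lefschetz theorem on $(1,1)$-classes. For an ample class $h$, the space $h^{m-1}H^2(X)$ has dimension $2$ by the Hard Lefschetz Theorem, so it spans $H^{m,m}(X)$.
\end{proof}

\begin{rem}
We do not know whether Theorem \ref{mainone} holds for $m\ge5$. Its proof uses the hypothesis $m\le4$ only for the vanishing (\ref{connectivity}) in odd degrees. Any construction must achieve a vanishing of this kind, since a smooth projective variety $X$ of dimension $n\ge2m$ with $h^{m,m}(X)=1$ has $H^j(X)=0$ for all odd $j\le m$.

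Indeed, otherwise there is a nonzero primitive class $\alpha$ of pure type and of some odd degree $j\le m$. The Hard Lefschetz Theorem gives $h^{j,j}(X)=1$, so $\alpha\overline\alpha=c\,h^j$ for the ample class $h$ and a constant $c$. The Hodge--Riemann relations give $c\ne0$. But $\alpha^2=0$, so squaring gives $h^{2j}=0$, which contradicts $2j\le n$.
\end{rem}

\begin{thebibliography}{Odo85}

\bibitem[AH62]{atiyah}
M.~F. Atiyah and F.~Hirzebruch.
\newblock Analytic cycles on complex manifolds.
\newblock {\em Topology}, 1:25--45, 1962.

\bibitem[Ara16]{arapura}
D.~Arapura.
\newblock Geometric Hodge structures with prescribed Hodge numbers.
\newblock In {\em Recent advances in Hodge theory}, London Math. Soc. Lecture Note Ser. 427, pages 414--421. Cambridge Univ. Press, 2016.

\bibitem[BH89]{beukers}
F.~Beukers and G.~Heckman.
\newblock Monodromy for the hypergeometric function ${}_nF_{n-1}$.
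\newblock {\em Invent. Math.}, 95(2):325--354, 1989.

\bibitem[Del71]{deligne}
P.~Deligne.
\newblock Th\'eorie de Hodge, II.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 40:5--57, 1971.

\bibitem[GM88]{gm}
M.~Goresky and R.~MacPherson.
\newblock {\em Stratified Morse theory}.
\newblock Ergeb. Math. Grenzgeb. (3) 14. Springer, 1988.

\bibitem[KV04]{kresch}
A.~Kresch and A.~Vistoli.
\newblock On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map.
\newblock {\em Bull. London Math. Soc.}, 36(2):188--192, 2004.

\bibitem[Odo85]{odoni}
R.~W.~K. Odoni.
\newblock The Galois theory of iterates and composites of polynomials.
\newblock {\em Proc. London Math. Soc. (3)}, 51(3):385--414, 1985.

\bibitem[PS19]{paulsen}
M.~Paulsen and S.~Schreieder.
\newblock The construction problem for Hodge numbers modulo an integer.
\newblock {\em Algebra Number Theory}, 13(10):2427--2434, 2019.

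\bibitem[Sch15]{schreieder}
S.~Schreieder.
\newblock On the construction problem for Hodge numbers.
\newblock {\em Geom. Topol.}, 19(1):295--342, 2015. Numbering as in arXiv:1301.0478.

\bibitem[Ser58]{serre}
J.-P. Serre.
\newblock Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$.
\newblock In {\em Symposium internacional de topolog\'{\i}a algebraica}, pages 24--53. UNAM and UNESCO, Mexico City, 1958.

\bibitem[Sim04]{simpson}
C.~Simpson.
\newblock The construction problem in K\"ahler geometry.
\newblock In {\em Different faces of geometry}, Int. Math. Ser. 3, pages 365--402. Kluwer/Plenum, 2004.

\bibitem[Tot15]{totaro}
B.~Totaro.
\newblock Hodge structures of type $(n,0,\ldots,0,n)$.
\newblock {\em Int. Math. Res. Not. IMRN}, (12):4097--4120, 2015.

\bibitem[Voi02]{voisin}
C.~Voisin.
\newblock {\em Hodge theory and complex algebraic geometry, I}.
\newblock Cambridge Stud. Adv. Math. 76. Cambridge Univ. Press, 2002.

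\end{thebibliography}

\end{document}
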